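\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\W}{\mathcal W}
\newcommand{\E}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\DC}{\mathbf{DC}}
\newcommand{\str}{\mathrm{str}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\conv}{\mathrm{conv}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sat}{Sat}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\coker}{coker}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{mydef}[theorem]{Definition}
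\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{para}[theorem]{}
\numberwithin{equation}{theorem}

\title{Saturated de Rham--Witt complexes with coefficients in an arbitrary crystal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fernando extended the saturated de Rham--Witt complex of Bhatt--Lurie--Mathew to coefficients in a unit-root $F$-crystal, and identified its cohomology on smooth varieties. We remove both the unit-root hypothesis and the smoothness hypothesis. Replacing Dieudonn\'e complexes by sequences of complexes linked by d\'ecalage, we attach a complex, defined by a universal property, to every finite locally free crystal on every scheme over a perfect field. No Frobenius structure is needed. On smooth varieties the complex computes crystalline cohomology, and on all proper varieties its cohomology is finitely generated. For an $F$-crystal on any variety, it computes convergent cohomology after inverting $p$. The rational comparison holds for all convergent isocrystals.
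\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The classical de Rham--Witt complex with coefficients}

Let $k$ be a perfect field of characteristic $p$ and $X$ a $k$-scheme. A finite locally free crystal $\E$ on $X$ can be evaluated on the thickenings $W_r(X)$. Tensoring with Illusie's de Rham--Witt complex (\cite{Il79}) gives \'Etesse's complexes
$$W_r\Omega^*_{X,\E}=W_r\Omega^*_X\otimes_{W_r\mathcal O_X}\E_{W_r(X)},\qquad W\Omega^*_{X,\E}=\varprojlim_r W_r\Omega^*_{X,\E}.$$

\begin{theorem}\label{thm:etesse}
(\cite[II, Th\'eor\`eme 2.1]{Et}; see also \cite[Theorem 3.8]{LZ})
If $X/k$ is smooth, there are functorial isomorphisms $Ru_{X/W_r*}\E\simeq W_r\Omega^*_{X,\E}$ and $Ru_{X/W*}\E\simeq W\Omega^*_{X,\E}$.
\end{theorem}

Berthelot (\cite{Be12}) weakened local freeness to flatness over $W$. He used this to compute the rigid cohomology of a singular proper variety, with constant coefficients, by a de Rham--Witt complex on a smooth ambient variety. For isocrystals and de Rham--Witt connections on smooth schemes, see also \cite{MB}.

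\subsection{The saturated de Rham--Witt complex with unit-root coefficients}

Bhatt--Lurie--Mathew (\cite{BLM}) define the saturated de Rham--Witt complex $\W\Omega^*_X$ within the category $\DC_{\str}$ of strict Dieudonn\'e complexes. It is $p$-torsionfree for every $X$, and it equals $W\Omega^*_X$ when $X$ is smooth. Fernando introduced coefficients into this theory.

\begin{theorem}\label{thm:fernando}
(\cite[\S1.3]{Fe24})
Let $\E$ be a unit-root $F$-crystal on $X$. On each affine open, the category of de Rham--Witt modules for $\E$ has an initial object. These glue to a complex $\W\Omega^*_{X,\E}$ with quasicoherent quotients $\W_r\Omega^*_{X,\E}$. If $X/k$ is smooth, this complex agrees with $W\Omega^*_{X,\E}$ and computes the crystalline cohomology of $\E$.
\end{theorem}

The unit-root hypothesis is imposed by the category $\DC_{\str}$: for the $F$-crystal $(\mathcal O,p)$, the same definition gives zero (Example \ref{ex:zero}). Fernando asks in \cite[\S1.6]{Fe24} for a larger category, still equipped with a strictification functor, which accommodates all $F$-crystals. Over the point $\Spec k$, arbitrary slopes are covered by Ekedahl's equivalence between $F$-gauges and complexes over the Raynaud ring, recently given a geometric proof by Zhang (\cite{Zh}).

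Theorem \ref{thm:fernando} also leaves open what the complex computes when $X$ is singular. For constant coefficients, finiteness and comparison with rigid cohomology were raised as questions by Illusie (\cite{Il21}; see also \cite[\S5]{Fe25}). Ogus (\cite{Og}) has treated toroidal singularities, and Fernando (\cite{Fe25}) has proved vanishing above the dimension.

\subsection{Summary of main results}

Crystals are finite locally free unless we say otherwise. A \emph{variety} is a separated $k$-scheme of finite type, possibly singular or nonreduced.

\begin{mydef}
A \emph{Dieudonn\'e chain} is a sequence $(M^*_n)_{n\ge0}$ of complexes of abelian groups, together with graded maps $F\colon M^*_n\to M^*_{n+1}$ satisfying $dF=pFd$.
\end{mydef}

Chains admit a strictification functor (Proposition \ref{prop:strictification}). A \emph{de Rham--Witt chain} over $(R,\E)$ is a strict chain of $\W\Omega^*_R$-modules whose $n$th term receives maps from the $n$th Frobenius pullback of $\E$ (Definition \ref{def:drw}).

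\begin{theorem}\label{thm:A}
(See \S\S\ref{sec:construction}--\ref{sec:frobenius}.)
For every $k$-algebra $R$ and every crystal $\E$ on $\Spec R$, there is an initial de Rham--Witt chain over $(R,\E)$. For a crystal on any $k$-scheme $X$, the zeroth terms of these chains form a complex $\W\Omega^*_{X,\E}$ of \'etale sheaves, and
$$\W_r\Omega^*_{X,\E}=\W_r\Omega^*_X\otimes_{W_r\mathcal O_X}\E_{W_r(X)}.$$
If $\E$ underlies a unit-root $F$-crystal, this is the complex of Theorem \ref{thm:fernando}.
\end{theorem}

In particular, on singular schemes too, Fernando's complex is independent of the Frobenius structure, and its $r$th quotient depends only on $\E$ modulo $p^r$. This answers the closing question of \cite{Fe24}.

\begin{theorem}\label{thm:B}
(See \S\ref{sec:classical}.)
Let $\E$ be a crystal on $X$. If $X$ is regular and locally Noetherian, the natural maps $W_r\Omega^*_{X,\E}\to\W_r\Omega^*_{X,\E}$ are isomorphisms. In particular, for $X/k$ smooth,
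$$Ru_{X/W_r*}\E\simeq\W_r\Omega^*_{X,\E}\qquad\text{and}\qquad Ru_{X/W*}\E\simeq\W\Omega^*_{X,\E}.$$
If $X$ is any variety, the kernel and cokernel of $W\Omega^*_{X,\E}\to\W\Omega^*_{X,\E}$ are killed by a power of $p$.
\end{theorem}

The next theorem identifies the rational cohomology without assuming smoothness or properness.

\begin{theorem}\label{thm:C}
(See \S\ref{sec:convergent}.)
Let $X$ be a variety.
\begin{enumerate}
\item To every convergent isocrystal $\cF$ on $X$ is attached a dg-module $\W\Omega^*_{X,\cF}$ over $\W\Omega^*_X[1/p]$, independent of any embedding, with a functorial isomorphism
$$R\Gamma_{\conv}(X/K,\cF)\simeq R\Gamma(X,\W\Omega^*_{X,\cF}).$$
\item If $\cF=\E^{\an}$ comes from an $F$-crystal $\E$, then $\W\Omega^*_{X,\cF}\simeq\W\Omega^*_{X,\E}[1/p]$, and the isomorphism in (1) respects Frobenius.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:D}
(See \S\ref{sec:finiteness}.)
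Let $\E$ be a crystal on a variety $X$. The sheaves $\W_r\Omega^i_{X,\E}$ are coherent over $W_r\mathcal O_X$. If $X$ is proper, then $R\Gamma(X,\W\Omega^*_{X,\E})$ is a perfect complex of $W$-modules whose derived reduction modulo $p^r$ is $R\Gamma(X,\W_r\Omega^*_{X,\E})$. If moreover $\E$ is an $F$-crystal, then
$$\mathbb H^*(X,\W\Omega^*_{X,\E})[1/p]\simeq H^*_{\mathrm{rig}}(X/K,\E^{\an}).$$
\end{theorem}

\subsection{New ingredients}

On a smooth scheme, the Cartier isomorphism identifies the cohomology of $\E$ with the d\'ecalage of the cohomology of $F_X^*\E$ (\cite[8.20]{BO}, \cite[\S7.3]{Og94}). One needs an isomorphism $F_X^*\E\simeq\E$ only to express this in terms of a single complex. Chains keep all the Frobenius pullbacks instead. Once this is done, the tensor product in Theorem \ref{thm:A} is already strict, so no lift of $R$ is required.

The tensor formula reduces the study of singular varieties to two properties of $\W\Omega^*_X$ itself: rational proper descent and coherence. Lacking a published reference, we prove both. Descent in degree zero is due to Berthelot--Bloch--Esnault (\cite{BBE}), and rational Witt differentials in the $h$-topology were studied by Ertl--Miller (\cite{ErM}). Our passage from derived blow-ups to arbitrary modifications follows Kerz--Strunk--Tamme (\cite{KST}). The principle that invariants insensitive to derived structure satisfy cdh descent comes from Land--Tamme (\cite{LT}); compare the treatment of rational syntomic cohomology by Elmanto--Morrow (\cite{EM}).

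\subsection{Outline}

Section \ref{ch:prelim} records the results we quote. Section \ref{ch:algebra} develops the algebra of chains and proves a finiteness criterion. In Section \ref{ch:def} we define and construct our complexes and prove Theorem \ref{thm:A}. Section \ref{ch:descent} treats descent, and Section \ref{ch:main} proves the other three theorems.

\subsection{Future directions}

Our integral results assume local freeness; we do not construct an integral theory for coherent crystals which are not locally free. For nonproper $X$, Theorem \ref{thm:C} concerns convergent cohomology. Obtaining rigid cohomology there would require growth conditions, which we do not consider.

\subsection{Notation}

We write $W=W(k)$, $W_r=W/p^r$ and $K=W[1/p]$. An \emph{$F$-crystal} is a crystal $\E$ with a map $\phi\colon F_X^*\E\to\E$ which is invertible up to a power of $p$. It is \emph{unit-root} if $\phi$ is invertible. Derived categories are regarded as $\infty$-categories and indexed cohomologically, and descent is always meant in the derived sense.

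\section{Preliminaries}\label{ch:prelim}

\subsection{Dieudonn\'e complexes}

\begin{para}\label{para:blm}
A Dieudonn\'e complex $(M^*,d,F)$ is \emph{saturated} if it is $p$-torsionfree and $F$ maps $M^i$ bijectively onto $\{x\in M^i:dx\in pM^{i+1}\}$. It then has an operator $V$ with $FV=VF=p$ and $FdV=d$. It is \emph{strict} if it also equals $\W M^*=\varprojlim\W_rM^*$, where $\W_rM^*=M^*/(V^rM^*+dV^rM^*)$. We use the following facts from \cite{BLM}.
\begin{enumerate}
\item[(a)] (\S\S2.6--2.8) If $M^*$ is saturated, then $F^r\colon\W_rM^i\to H^i(M^*/p^r)$ is bijective and $M^*/p^r\to\W_rM^*$ is a quasi-isomorphism. The complex $\W M^*$ is strict and $p$-adically complete, and has the same quotients $\W_r$ as $M^*$.
\item[(b)] (\S\S2.3, 2.7, 3.4, 3.5, 4.1) The functor $\W\Sat$ is left adjoint to the inclusion of strict objects, for both Dieudonn\'e complexes and Dieudonn\'e algebras. The functor $R\mapsto\W\Omega^*_R$ to strict Dieudonn\'e algebras is a left adjoint, and $\W\Omega^*_R=\W\Omega^*_{R_{\red}}$.
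\item[(c)] (Corollary 4.2.3) If $A$ is $p$-torsionfree with a Frobenius lift, then $\W\Omega^*_{A/p}=\W\Sat(\widehat\Omega^*_A)$.
\item[(d)] (Theorems 4.4.12, 5.3.7) The maps $\zeta_r\colon W_r\Omega^*_R\to\W_r\Omega^*_R$ are isomorphisms for regular Noetherian $R$. The $\W_r\Omega^i$ are quasicoherent \'etale sheaves of $W_r\mathcal O$-modules.
\end{enumerate}
We put $\zeta=\varprojlim\zeta_r$. The absolute Frobenius of $R$ acts on $\W\Omega^i_R$ by $p^iF$ (\cite[\S4.3]{Fe24}).
\end{para}

\subsection{Crystals on Witt vectors}

\begin{para}\label{para:crystal}
Let $\E$ be a crystal on $\Spec R$. Let $\E_n$ be its $n$th Frobenius pullback, and put $E_n=\varprojlim_r\E_n(W_r(R))$. The surjections $W_{r+1}(R)\to W_r(R)$ have nilpotent kernels. Hence $E_n$ is a finite projective $W(R)$-module with reductions $\E_n(W_r(R))$, and its formation commutes with base change in $R$. In particular, there is a semilinear map $F\colon E_n\to E_{n+1}$ which induces an isomorphism $W(R)\otimes_{F,W(R)}E_n\simeq E_{n+1}$.

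The module $\E_n(W_r(R))$ has a functorial integrable connection with values in the PD-differentials $\Omega^1_{W_r(R),\gamma}$ (\cite[II, Proposition 1.1.5]{Et}). We denote its de Rham complex by $\dR(\E_n(W_r(R),\gamma))$. Extending scalars to $\W_r\Omega^*_R$ and taking the limit gives a dg-module
$$T^*_n=\W\Omega^*_R\otimes_{W(R)}E_n,\qquad d(\omega e)=d\omega\cdot e+(-1)^{|\omega|}\omega\cdot\nabla e.$$
Functoriality with respect to the absolute Frobenius says that
\begin{equation}\label{eq:nablaF}
\nabla(Fe)=p\,(F\otimes F)(\nabla e)\qquad(e\in E_n).
\end{equation}
\end{para}

\subsection{Convergent isocrystals}

\begin{para}\label{para:conv}
Let $A=W\langle t_1,\dots,t_m\rangle$, $R=A/I$ with $p\in I$, and $Y=\Spec R$. Let $]Y[$ be the tube of $Y$, and let $B$ be the affinoid algebra of the closed tube $\{|f|\le|p|^{1/p}\text{ for all }f\in I\}$. Then $B=B^\circ[1/p]$, where $B^\circ$ is the closed $A$-subalgebra generated by the $f^p/p$ for $f\in I$. A convergent isocrystal $\cF$ on $Y$ gives a vector bundle with integrable connection on $]Y[$, compatibly with pullback (\cite{Be96}, \cite{Og84}). We use the following facts.
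\begin{enumerate}
\item[(a)] (\cite{Og90}) The de Rham complex on the tube computes convergent cohomology. As $]Y[$ is quasi-Stein, $R\Gamma_{\conv}(Y/K,\cF)=\Gamma(]Y[,\Omega^*\otimes\cF)$. On proper varieties, convergent and rigid cohomology agree.
\item[(b)] (\cite{Ts}, applied to the pair $(X,X)$) Convergent cohomology with coefficients in a convergent isocrystal on a variety $X$ satisfies descent for proper hypercovers of $X$.
\item[(c)] (\cite[Theorems 0.7.2, 0.7.7]{Og90}) Suppose $Y$ is smooth. Let $D$ be the completed PD-envelope of $I$, which is $p$-torsionfree and hence a $B^\circ$-algebra. There is a $p$-torsionfree crystal $\cL$ of finite type, not necessarily locally free, with a horizontal identification $\cL(D)[1/p]=D[1/p]\otimes_B\cF(B)$. The resulting map
$$\Gamma(]Y[,\Omega^*\otimes\cF)\to\widehat\Omega^*_A\otimes_A\cL(D)[1/p]$$
is a quasi-isomorphism.
\item[(d)] (\cite[\S3]{Be12}) For $Y$ and $\cL$ as in (c), the PD-map $D\to W(R)$ given by $t_j\mapsto[t_j]$ induces a quasi-isomorphism
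$$\widehat\Omega^*_A\otimes_A\cL(D)\to\varprojlim_r\big(W_r\Omega^*_R\otimes_D\cL(D)\big).$$
\item[(e)] (\cite[\S2]{Og84}, \cite[\S2.4]{Be96}) An $F$-crystal $\E$ determines a convergent $F$-isocrystal $\E^{\an}$. If $h\colon R\to B^\circ/p$ is induced by the $p$th power map of $A/p$, then $\E^{\an}(B)=(h^*\E)(B^\circ)[1/p]$ as a module with connection. (Larger closed tubes use higher powers of Frobenius, and $\phi$ provides the gluing.)
\end{enumerate}
\end{para}

\section{Algebra with Dieudonn\'e chains}\label{ch:algebra}

\subsection{Strictification}

\begin{mydef}
A chain $M$ is \emph{saturated} if every $M^*_n$ is $p$-torsionfree and
$$F\colon M^i_n\to\{x\in M^i_{n+1}:dx\in pM^{i+1}_{n+1}\}$$
is bijective. Equivalently, the maps $p^iF$ identify $M^*_n$ with the d\'ecalage $\eta_pM^*_{n+1}$. There is then a unique $V\colon M^*_{n+1}\to M^*_n$ with $FV=p$, and we set
$$\W_rM^*_n=M^*_n/(V^rM^*_{n+r}+dV^rM^*_{n+r}).$$
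A saturated chain is \emph{strict} if $M^*_n=\varprojlim_r\W_rM^*_n$ for all $n$. The \emph{shift} of $M$ is the chain $M(1)$ with $M(1)_n=M_{n+1}$. We regard a Dieudonn\'e complex as a constant chain.
\end{mydef}

\begin{proposition}\label{prop:strictification}
\hspace{0in}
\begin{enumerate}
\item If $M$ is saturated, then $M^*_n/p^r\to\W_rM^*_n$ is a quasi-isomorphism.
\item The inclusion of strict chains into chains has a left adjoint $\W\Sat$. It commutes with the shift and extends the strictification of Dieudonn\'e complexes.
\end{enumerate}
\end{proposition}

\begin{proof}
Extend a saturated chain to negative indices by $M_n=\eta_pM_{n+1}$. Then $M^{\oplus}=\bigoplus_{n\in\Z}M_n$ is a saturated Dieudonn\'e complex on which $d,F,V$ have weights $0,1,-1$. Part (1) is the weight-$n$ component of \ref{para:blm}(a).

For a general chain, let $\overline M$ be its quotient by $p$-power torsion, and put $\Sat(M)_n=\varinjlim_m\eta_p^m\overline M_{n+m}$. This chain is saturated because $\eta_p$ commutes with filtered colimits, and it equals $M$ if $M$ is saturated. Each of its elements is carried into the image of $M$ by a power of $F$. So every map from $M$ to a saturated chain extends uniquely to $\Sat(M)$.

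Now let $M$ be saturated, and put $(\W M)_n=\varprojlim_r\W_rM_n$. The weight projectors of $M^{\oplus}$ extend continuously to $\W(M^{\oplus})$, with images $(\W M)_n$, and they still commute with $d,F,V$ up to the shift in weight. Applying them to \ref{para:blm}(a) shows that $\W M$ is saturated and has the same quotients $\W_r$ as $M$. Thus it is strict. Maps of saturated chains commute with $V$, so maps from $M$ to a strict chain extend uniquely to $\W M$. The last sentence of (2) follows from the formulas.
\end{proof}

\begin{mydef}
An \emph{$F$-chain} is a chain $M$ with a morphism $\Phi\colon M(1)\to M$.
\end{mydef}

\begin{para}\label{para:Fchain}
By Proposition \ref{prop:strictification}, $\W\Sat$ also strictifies $F$-chains. The strict $F$-chains with $\Phi$ invertible form a category equivalent to $\DC_{\str}$, via $M\mapsto(M_0,\Phi F)$. For any strict $F$-chain, $(M_0,\Phi F)$ is a Dieudonn\'e complex, and its canonical map to $\eta_pM_0$ is
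$$M_0\simeq\eta_pM_1\xrightarrow{\ \eta_p\Phi\ }\eta_pM_0.$$
So $\Phi$ controls the failure of saturation, as requested in \cite[\S1.6]{Fe24}.
\end{para}

\subsection{Modules and a finiteness criterion}

\begin{para}
A chain $M$ is a \emph{$\W\Omega^*_R$-module} if each $M^*_n$ is a left dg-module over $\W\Omega^*_R$ and $F(am)=Fa\cdot Fm$. If $M$ is saturated, injectivity of $F$ gives
$$a\cdot Vm=V(Fa\cdot m),\qquad Va\cdot m=V(a\cdot Fm).$$
With the Leibniz rule, these identities make $\W_rM^*_n$ a dg-module over $\W_r\Omega^*_R$, as in \cite[\S3.3]{Fe24}.
\end{para}

\begin{para}
For the rest of this subsection, $P$ is a polynomial $k$-algebra in finitely many variables, and modules are $W\Omega^*_P$-modules in Dieudonn\'e complexes. Call a saturated module $N$ \emph{finite} if $\W_1N^*$ is finitely generated over $P$.

On a dg-module killed by $p$, the action of $W(P)$ through $F$ factors through $P$ and commutes with $d$. We call this the \emph{twisted action}. By \ref{para:blm}(a), $N$ is finite if and only if $H^*(N/p)$ is finitely generated for the twisted action. In that case $\W_1N^*$ is finitely generated for the twisted action as well, since Frobenius is finite on $P$.
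\end{para}

\begin{lemma}\label{lem:sub}
Let $S\subset N$ be saturated modules with $pN\subset S$. If $N$ is finite, so is $S$.
\end{lemma}

\begin{proof}
The operators $d,F,V$ pass to $Q=N/S$. We claim that $VQ$ contains no nonzero cycle. Suppose $x\in N$ and $dVx\in S$. Then $dx=FdVx\in S$, so $px$ is an element of $S$ whose differential lies in $pS$. Hence $px=Fy$ with $y\in S$. Since $px=FVx$ and $F$ is injective, $Vx=y\in S$. This proves the claim.

It follows that a cycle of $Q$ lying in $VQ+dVQ$ is a boundary. So $H^*(Q)$ is a subquotient of $Q/(VQ+dVQ)$, and thus of $\W_1N^*$. All maps here are linear for the twisted action, so $H^*(Q)$ is finitely generated. The exact sequences
$$0\to S/pN\to N/pN\to Q\to0,\qquad 0\to Q\xrightarrow{p}S/pS\to S/pN\to0$$
now show that $H^*(S/p)$ is finitely generated.
\end{proof}

\begin{proposition}\label{prop:criterion}
Let $u\colon N\to N'$ be a map of saturated modules whose cokernel is killed by $p^c$. If $N$ is finite, so is $N'$.
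\end{proposition}

\begin{proof}
Put $N_j=u^{-1}(p^jN')$. We first check that $N_j$ is saturated. Let $x\in N_j$ with $dx\in pN_j$. Write $x=Fy$ and $u(x)=p^jz$. Then $dz\in pN'$, so $z=Fz'$. Injectivity of $F$ gives $u(y)=p^jz'$, that is, $y\in N_j$.

Since $pN_j\subset N_{j+1}\subset N_j$, Lemma \ref{lem:sub} shows inductively that every $N_j$ is finite. The map $p^{-c}u\colon N_c\to N'$ is surjective, hence surjective on $\W_1$.
\end{proof}

\section{Definition and first properties}\label{ch:def}

\subsection{de Rham--Witt chains over a $k$-algebra}

Fix a $k$-algebra $R$ and a crystal $\E$ on $\Spec R$, with the notation of \ref{para:crystal}. The following definition is modeled on \cite[\S4.1]{Fe24}.

\begin{mydef}\label{def:drw}
A \emph{de Rham--Witt chain over $(R,\E)$} is a strict chain $M$ with a $\W\Omega^*_R$-module structure and maps of dg-$\Omega^*_{W_r(R),\gamma}$-modules
$$\iota_{r,n}\colon\dR(\E_n(W_r(R),\gamma))\to\W_rM^*_n\qquad(r\ge1,\ n\ge0).$$
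These must commute with the quotient maps as $r$ varies, and must satisfy $F\iota_{r+1,n}=\iota_{r,n+1}F$ in degree $0$. Morphisms are maps of module chains which respect the $\iota_{r,n}$.

The \emph{saturated de Rham--Witt complex} $\W\Omega^*_{R,\E}$ is the term $M^*_0$ of an initial object $M$, and $\W_r\Omega^*_{R,\E}=\W_rM^*_0$.
\end{mydef}

\subsection{The initial object}\label{sec:construction}

\begin{theorem}\label{thm:initial}
The complexes $T^*_n=\W\Omega^*_R\otimes_{W(R)}E_n$, with the maps $F\otimes F$, form a strict chain, and
$$\W_rT^*_n=\W_r\Omega^*_R\otimes_{W(R)}E_n.$$
With the evident maps $\iota_{r,n}$, this is an initial de Rham--Witt chain over $(R,\E)$.
\end{theorem}

\begin{proof}
Write $A^*=\W\Omega^*_R$. The identity $dF=pFd$ on $T$ follows from \eqref{eq:nablaF} and the Leibniz rule. Each $T^*_n$ is $p$-torsionfree because $E_n$ is flat.

Let $F^r_*A^*$ denote $A^*$ with $W(R)$ acting through $F^r$. We identify $T^*_{n+r}$ with $F^r_*A^*\otimes E_n$ by $\omega\cdot F^re\leftrightarrow\omega\otimes e$. Then $F\colon T_n\to T_{n+1}$ becomes $F\otimes1$. By \eqref{eq:nablaF}, the differential of $T_{n+1}/p$ becomes $d\otimes1$. Since $A^*$ is saturated, we have an exact sequence of $W(R)$-modules
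$$0\to A^i\xrightarrow{F}F_*A^i\xrightarrow{d}F_*A^{i+1}/p.$$
Tensoring with $E_n$ shows that $T$ is saturated.

The map $V^r\colon T_{n+r}\to T_n$ is $V^r\otimes1$, so its image is $V^rA^*\otimes E_n$. As $V^rA^*$ is an ideal, for $\omega\in V^rA^*$ and $e\in E_n$ we have $d(\omega e)\equiv d\omega\cdot e$ modulo this image. Therefore
$$V^rT^*_{n+r}+dV^rT^*_{n+r}=(V^rA^*+dV^rA^*)\otimes E_n.$$
This computes $\W_rT^*_n$. Tensoring with the finite projective module $E_n$ commutes with limits, so $T$ is strict. Extension of scalars along $\Omega^*_{W_r(R),\gamma}\to\W_rA^*$ gives the maps $\iota_{r,n}$.

Let $M$ be any de Rham--Witt chain. In the limit over $r$, its structure maps give $W(R)$-linear maps $\iota_n\colon E_n\to M^0_n$. A morphism $T\to M$ must send $\omega e$ to $\omega\cdot\iota_n(e)$. Conversely, this formula defines maps of graded $A^*$-modules. To see that they commute with $d$ and $F$, it suffices to check on $E_n$ and after projecting to every $\W_rM$. There it holds by the conditions on the $\iota_{r,n}$.
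\end{proof}

\begin{corollary}\label{cor:sheaf}
For a crystal $\E$ on a $k$-scheme $X$, the complexes $\W_r\Omega^*_{R,\E}$ define a complex of \'etale sheaves with quasicoherent terms $\W_r\Omega^i_X\otimes\E_{W_r(X)}$. Their limit $\W\Omega^*_{X,\E}$ has sections $\W\Omega^*_{R,\E}$ on $\Spec R$, and its terms have no higher cohomology on affines.
\end{corollary}

\begin{proof}
The first statement follows from the theorem and \ref{para:blm}(d). The second holds for any tower of quasicoherent sheaves with surjective transition maps.
\end{proof}

\subsection{Frobenius structures}\label{sec:frobenius}

Suppose now that $(\E,\phi)$ is an $F$-crystal. The pullbacks of $\phi$ give maps $\E_{n+1}\to\E_n$. A \emph{de Rham--Witt $F$-chain} is a de Rham--Witt chain $M$ with a map of module chains $\Phi\colon M(1)\to M$ compatible with these maps through the $\iota_{r,n}$.

\begin{proposition}\label{prop:unitroot}
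The chain $T$ is naturally an initial de Rham--Witt $F$-chain. If $\E$ is unit-root, then $(T_0,\Phi F)$ is Fernando's saturated de Rham--Witt complex.
\end{proposition}

\begin{proof}
The maps $E_{n+1}\to E_n$ are horizontal and commute with $F$, so they define $\Phi$ on $T$. For any de Rham--Witt $F$-chain $M$, the unique map $T\to M$ commutes with $\Phi$, because it does so on the generators $E_n$.

Suppose $\phi$ is invertible. If $\Phi$ is invertible on $M$, we may identify every $M_n$ with $M_0$ and every $\E_n$ with $\E$. The data of $M$ then become a strict $\W\Omega^*_R$-module $M_0$ with dg-module maps $\dR(\E(W_r(R),\gamma))\to\W_rM_0^*$, compatible with quotients and with Frobenius in degree $0$. This is a de Rham--Witt module in the sense of \cite[\S4.1]{Fe24}. Thus Fernando's category is equivalent to a full subcategory which contains $T$, and $T$ is initial there.
\end{proof}

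This completes the proof of Theorem \ref{thm:A}.

\begin{example}\label{ex:zero}
Apply Fernando's definition unchanged to $\E=\mathcal O$ with $\phi=p$. In any de Rham--Witt module, the image $x$ of $1$ satisfies $Fx=px=FVx$. Hence $x=V^rx$ for every $r$, and $x=0$ by strictness. The initial object is therefore zero. Our initial object is the constant chain $\W\Omega^*_R$ with $\Phi=p$.
\end{example}

\section{Descent on singular varieties}\label{ch:descent}

\subsection{An auxiliary functor}

\begin{para}\label{para:G}
For a functor $H$ from finitely generated polynomial $k$-algebras to abelian groups, let $LH$ be its extension to animated $k$-algebras which preserves sifted colimits, with values in $D^{\le0}(\Z)$. Fix $i\ge0$ and put
$$G=L(W\Omega^i[1/p]).$$
For an ordinary algebra $R$ there are natural maps $G(R)\to W\Omega^i_R[1/p]\to\W\Omega^i_R[1/p]$. If $R$ has finite type, it has a simplicial resolution $P_\bullet$ by finitely generated polynomial algebras. Then $G(R)$ is the complex associated to $W\Omega^i_{P_\bullet}[1/p]$. The restriction maps of $W_r\Omega^i_{P_\bullet}$ are termwise surjective, so
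\begin{equation}\label{eq:Rlim}
G(R)=\big(R\varprojlim_r LW_r\Omega^i(R)\big)[1/p].
\end{equation}
\end{para}

\begin{lemma}\label{lem:basic}
\hspace{0in}
\begin{enumerate}
\item For every animated $k$-algebra $R$, we have $G(R)\simeq G((\pi_0R)_{\red})$.
\item For smooth $R$, we have $G(R)\simeq W\Omega^i_R[1/p]$.
\item The functor $G$ satisfies Zariski descent, and so extends to (derived) schemes.
\item The functor $G$ takes the blow-up square of $\A^m\times\A^a$ along $0\times\A^a$ to a cartesian square.
\end{enumerate}
\end{lemma}

\begin{proof}
As $k$ is perfect, we can make Frobenius $k$-linear by twisting the $k$-algebra structure of its target, and twisting preserves polynomial algebras. On these, Frobenius acts on $G$ by $p^iF$, which is invertible since $FV=VF=p$. By passage to colimits, $G$ inverts Frobenius on all animated algebras, and $G(R)=G(R_{\mathrm{perf}})$. The perfection is discrete (\cite[Proposition 11.6]{BS}), so it depends only on $(\pi_0R)_{\red}$. This proves (1). By (1) and filtered colimits, it suffices to prove (3) for algebras of finite type.

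Consider the analogues of (2)--(4), on algebras of finite type, for $LH$, where $H$ is a functor from smooth algebras to abelian groups. If they hold for two terms of a short exact sequence, they hold for the third. They hold for $H=\Omega^j$, by the formula $L\Omega^j=\bigwedge^jL_{-/k}$ and the blow-up formula for Hodge cohomology (\cite[IV.1]{Gr}). The Cartier operator gives exact sequences
$$0\to B^j_1\to Z^j_{n+1}\to Z^j_n\to0,\qquad0\to B^j_1\to B^j_{n+1}\to B^j_n\to0$$
for the iterated cycles and boundaries, where $Z^j_0=\Omega^j$ and $B^j_0=0$. Also $B^0_1=0$ and $B^{j+1}_1=\Omega^j/Z^j_1$. By induction on $j$ and $n$, the properties hold for all $B^j_n$ and $Z^j_n$. The exact sequences
$$0\to\Omega^i/B^i_r\to\ker(W_{r+1}\Omega^i\to W_r\Omega^i)\to\Omega^{i-1}/Z^{i-1}_r\to0$$
of \cite[I, Corollaire 3.9]{Il79} then give them for $W_r\Omega^i$. Conditions (3) and (4) can be expressed by finite limits, so \eqref{eq:Rlim} gives (2)--(4) for $G$.
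\end{proof}

\begin{lemma}\label{lem:basechange}
Consider a diagram $(U_\alpha)$ of varieties over $\A^m$ which is either a commutative square or a morphism invariant under a finite group acting on its source. If $G(U_\alpha\times\A^a)$ is a limit diagram for all $a\geq0$, then so is $G(U_\alpha\times_{\A^m}T)$ for every variety $T$ over $\A^m$.
\end{lemma}

\begin{proof}
Let $R$ range over animated $k[t_1,\dots,t_m]$-algebras, and form the derived base changes $U_{\alpha,R}$. A finite affine cover of $U_\alpha$ expresses $R\mapsto G(U_{\alpha,R})$ as a finite limit of functors $R\mapsto G(B\otimes^L_{k[t]}R)$, each of which preserves sifted colimits. In $D(\Q)$, finite limits and invariants under finite groups commute with colimits. So the class of $R$ for which $G(U_{\alpha,R})$ is a limit diagram is closed under sifted colimits. It contains the finitely generated polynomial algebras over $k[t]$, hence all $R$. By Lemma \ref{lem:basic}(1) we may replace derived base change by ordinary base change. Zariski descent gives the case of nonaffine $T$.
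\end{proof}

\subsection{Excision and finite covers}

\begin{para}\label{para:blowup}
For $Z\subset T$ closed, let $G(T,Z)$ be the fiber of $G(T)\to G(Z)$. Suppose $Z$ is cut out by functions $f_1,\dots,f_m$. Let $\widetilde T$ be the pullback of the blow-up of $\A^m$ at the origin along $(f_1,\dots,f_m)$. Lemmas \ref{lem:basic}(4) and \ref{lem:basechange} give
\begin{equation}\label{eq:blowup}
G(T,Z)\simeq G(\widetilde T,\mathbb P^{m-1}_Z).
\end{equation}
\end{para}

\begin{lemma}\label{lem:closed}
For closed subsets $A,B$ of a variety $T$, restriction gives $G(A\cup B,A)\simeq G(B,A\cap B)$.
\end{lemma}

\begin{proof}
We start with the axes in $\A^2$; an extra factor $\A^a$ is understood throughout this paragraph. Apply \eqref{eq:blowup} to $T=\A^1$ and $(f_1,f_2)=(x,0)$. Then $\widetilde T=\{xv=0\}\subset\A^1\times\mathbb P^1$, with coordinates $(x,[u:v])$. The map $\widetilde T\to\A^1$ has the section $v=0$, so restriction along that section is an isomorphism
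$$G(\widetilde T,\{x=0\})\simeq G(\A^1,0).$$
The open set $v\ne0$ is contained in $\{x=0\}$. By Zariski descent, we may therefore replace $\widetilde T$ by the open set $u\ne0$. This open set is the union of the axes, so the lemma holds for them.

For the general case we may assume $T$ affine. Call a pair $(A,B)$ \emph{good} if the lemma holds for $(A\cap Y,B\cap Y)$ for every closed $Y\subset T$. This is symmetric in $A$ and $B$, since the assertion is that a square is cartesian. By the first paragraph and Lemma \ref{lem:basechange}, every pair $(V(f),V(g))$ is good.

Suppose $(A,B_1)$ and $(A,B_2)$ are good, and put $B=B_1\cap B_2$. Taking $Y=A\cup B_2$ for the first pair and $Y=B_1$ for the second gives
$$G(A\cup B,A)\simeq G((A\cap B_1)\cup B,A\cap B_1)\simeq G(B,A\cap B).$$
The same argument works inside any closed subset, so $(A,B)$ is good. Every closed subset is a finite intersection of sets $V(f)$, so all pairs are good.
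\end{proof}

\begin{lemma}\label{lem:excision}
Let $f\colon T'\to T$ be a proper map of varieties which is an isomorphism outside a closed subscheme $Z\subset T$. Then $G(T,Z)\simeq G(T',f^{-1}Z)$.
\end{lemma}

\begin{proof}
For closed immersions, this is Lemma \ref{lem:closed}. Next let $f$ be a blow-up with center $Z_0$ supported in $Z$. We may assume $T$ affine. Choose equations for $Z_0$ and form $\widetilde T$ as in \ref{para:blowup}. Applying \eqref{eq:blowup} to both $T$ and $Z$, and taking fibers, gives $G(T,Z)\simeq G(\widetilde T,\widetilde T\times_TZ)$. Now $T'\to\widetilde T$ is a closed immersion which is an isomorphism outside $Z$, so the lemma holds for $f$.

In general, \cite[tag \texttt{081T}]{St}, applied twice, gives maps $T_2\to T_1\to T'\to T$ such that $T_1\to T$ and $T_2\to T'$ are blow-ups with centers over $Z$. We obtain three consecutive maps of relative complexes in which both twofold composites are isomorphisms. Hence all three are isomorphisms.
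\end{proof}

\begin{para}
A monic polynomial $g$ of degree $m$ over $\Gamma(T,\mathcal O)$ defines a map $T\to\A^m/S_m\simeq\A^m$. Let $T_g\to T$ be the pullback of the quotient map $\A^m\to\A^m/S_m$. It is finite, flat and surjective, and $g$ splits into linear factors on $T_g$.
\end{para}

\begin{lemma}\label{lem:split}
We have $G(T)\simeq G(T_g)^{hS_m}$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:basechange}, it suffices to treat $\A^m\times\A^a\to(\A^m/S_m)\times\A^a$. Put $A'=\Z[x_1,\dots,x_m,z_1,\dots,z_a]$ and $A=A'^{S_m}$, which is also a polynomial ring. Raising the variables to the $p$th power defines a Frobenius lift on $A'$. It restricts to a Frobenius lift on $A$, since $A\cap pA'=pA$.

The inclusion $j\colon\Omega^*_A\to(\Omega^*_{A'})^{S_m}$ is an isomorphism after tensoring with $\Q$, by Solomon's theorem (\cite{So}). Both sides are finite $A$-modules, so the cokernel is killed by an integer $c>0$. Thus $c\sum_{\sigma\in S_m}\sigma$ defines a map $\tau\colon\Omega^*_{A'}\to\Omega^*_A$ of Dieudonn\'e complexes with
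$$\tau j=c\cdot m!,\qquad j\tau=c\sum_\sigma\sigma.$$
Tensor with $W$, complete, and strictify. By \ref{para:blm}(c), we obtain the same identities between $W\Omega^*_{A\otimes k}$ and $W\Omega^*_{A'\otimes k}$. Inverting $p$ proves the lemma.
\end{proof}

\subsection{Proper descent}

\begin{lemma}\label{lem:induction}
Let $C$ be a $D(\Q)$-valued Zariski sheaf on varieties over $X$ which satisfies the conclusions of Lemmas \ref{lem:excision} and \ref{lem:split}. Fix $n\in\Z$. Suppose every $T$ admits a proper surjection $Y\to T$ with $C(Y)\in D^{\ge n}$. Then $C(T)\in D^{\ge n}$ for every $T$.
\end{lemma}

\begin{proof}
Excision with $T'=\emptyset$ and $Z=T_{\red}$ shows that $C$ is insensitive to nilpotents. We induct on $d=\dim T$, starting from the empty scheme. Let $T'\to T$ be a proper map of reduced varieties which is an isomorphism outside $Z$, where $Z$ and its preimage $Z'$ have dimension less than $d$. The exact sequence
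$$H^{j-1}C(Z')\to H^jC(T)\to H^jC(T')\oplus H^jC(Z)$$
and the inductive hypothesis show that $H^jC(T)\to H^jC(T')$ is injective for $j<n$.

By Zariski descent, we may assume $T$ affine. By the injectivity just proved, we may replace it by its irreducible components, and so assume it integral, with function field $\kappa$. Choose $Y\to T$ as in the hypothesis, and let $L$ be the residue field of a closed point of its generic fiber. Choose generators of $L/\kappa$ which are integral over $\mathcal O(T)$, and a monic $g\in\mathcal O(T)[t]$ vanishing on all of them.

The generic points of $T_g$ lie over $\kappa$, and $g$ splits in their residue fields. These fields therefore contain copies of $L$. So a dense open subset of $(T_g)_{\red}$ maps to $Y$ over $T$. Let $T'$ be the reduced closure of the graph in $T_g\times_TY$. For $j<n$, the maps
$$H^jC(T)\to H^jC(T_g)\to H^jC(T')$$
are injective: the first is the inclusion of the $S_m$-invariants, and the second is covered by the first paragraph. Their composite factors through $H^jC(Y)=0$.
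\end{proof}

\begin{proposition}\label{prop:descent}
The functor $G$ satisfies descent for proper hypercovers of varieties. For $R$ of finite type, $G(R)$ is concentrated in degree $0$.
\end{proposition}

\begin{proof}
By de Jong's theorem (\cite{dJ}), every variety admits a proper surjection from a smooth variety $Y$. We have $G(Y)\in D^{\ge0}$ by Lemma \ref{lem:basic}. So Lemma \ref{lem:induction} shows that $G$ takes values in $D^{\ge0}$ on all varieties. As $G(R)\in D^{\le0}$ by definition, the second claim follows.

Let $Y_\bullet$ be the \v Cech nerve of a proper surjection $Y\to X$, and let $C(T)$ be the fiber of $G(T)\to\Tot G(T\times_XY_\bullet)$. Since limits commute with limits, $C$ inherits Zariski descent and the conclusions of Lemmas \ref{lem:excision} and \ref{lem:split}. It vanishes on $T\times_XY$, where the cover has a section. Lemma \ref{lem:induction}, applied for all $n$, gives $C=0$. Thus $G$ is a sheaf for proper covers. A sheaf with values in $D^{\ge0}$ automatically satisfies descent for hypercovers, because truncated objects are hypercomplete (\cite[\S\S6.5.2--6.5.3]{Lu}).
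\end{proof}

\begin{theorem}\label{thm:isogeny}
Let $R$ be a $k$-algebra of finite type, and $P\to R$ a surjection from a finitely generated polynomial algebra. Then $G(R)\simeq\W\Omega^i_R[1/p]$. A power of $p$ kills the kernel and cokernel of $\zeta\colon W\Omega^*_R\to\W\Omega^*_R$, and also the cokernel of $W\Omega^*_P\to\W\Omega^*_R$.
\end{theorem}

\begin{proof}
Choose $P_\bullet$ as in \ref{para:G} with $P_0=P$. Using de Jong's theorem, choose a proper hypercover $X_\bullet\to\Spec R$ by smooth varieties. Taking differences of face maps, define
$$M=\coker(W\Omega^*_{P_1}\to W\Omega^*_{P_0}),\qquad N=\ker\big(\Gamma(X_0,W\Omega^*)\to\Gamma(X_1,W\Omega^*)\big).$$
The face maps $P_1\rightrightarrows P_0$ have a common section, so $M$ is also the coequalizer in Dieudonn\'e algebras. Left adjoints preserve coequalizers. Hence, by \ref{para:blm}(b), the natural map $\rho\colon M\to\W\Omega^*_R$ is a strictification. The complex $N$ is a finite limit of strict complexes, so it is strict. Let $g\colon\W\Omega^*_R\to N$ be the pullback map, and put $f=g\rho$.

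In degree $i$, the map $f[1/p]$ is $H^0G(R)\to H^0\Tot G(X_\bullet)$, which is an isomorphism by Proposition \ref{prop:descent}. So the kernel and cokernel of $f$ are $p$-power torsion. They are also derived $p$-complete and live in finitely many degrees. They are therefore killed by a single power $p^b$ (\cite[tag \texttt{0CQY}]{St}).

For $y\in N$, choose $x\in M$ with $f(x)=p^by$, and set $v(y)=p^bx$. This is a well-defined map $v\colon N\to M$ of Dieudonn\'e complexes, and $(vg)\rho=p^{2b}$. Hence $\rho(vg)\rho=p^{2b}\rho$, and the universal property of $\rho$ gives $\rho(vg)=p^{2b}$. Thus $p^{2b}$ kills the kernel and cokernel of $\rho$. Since $G(R)=M^i[1/p]$, this proves everything except the claim about $\zeta$.

For that claim, factor $\rho$ as $M\to W\Omega^*_R\xrightarrow{\zeta}\W\Omega^*_R$. It suffices to show that the first map is surjective. By the universal property of the classical pro-complex (\cite[I, Th\'eor\`eme 1.3]{Il79}), $W_r\Omega^*_R$ is the cokernel of $W_r\Omega^*_{P_1}\to W_r\Omega^*_{P_0}$. So the kernels of $W_r\Omega^*_{P_0}\to W_r\Omega^*_R$ have surjective transition maps, and surjectivity passes to the limit.
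\end{proof}

\begin{corollary}\label{cor:descent}
Let $X$ be a variety, and let $\mathcal M^*$ be a presheaf of complexes in nonnegative degrees on affine varieties over $X$. Suppose that, on the affine varieties over each affine open of $X$, every $\mathcal M^i$ is a direct summand of a finite sum of copies of $\W\Omega^i[1/p]$. Then $\mathcal M^*$ satisfies Zariski descent, and its extension to varieties over $X$ satisfies descent for proper hypercovers of $X$.
\end{corollary}

\begin{proof}
For a single $\mathcal M^i$ over an affine open, this follows from Lemma \ref{lem:basic}(3), Proposition \ref{prop:descent} and Theorem \ref{thm:isogeny}, since descent passes to direct summands. A finite affine cover gives it over $X$. Finally, $\mathcal M^*$ is the limit of its stupid truncations, each of which is a finite extension of shifts of the $\mathcal M^i$.
\end{proof}

\section{Proofs of main results}\label{ch:main}

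\subsection{Comparison to the classical complex and to crystalline cohomology}\label{sec:classical}

\begin{proof}[Proof of Theorem \ref{thm:B}]
On an affine open $\Spec R$, Theorem \ref{thm:initial} identifies the comparison maps with $\zeta_r\otimes E_0$ and $\zeta\otimes E_0$. In the regular case they are isomorphisms by \ref{para:blm}(d). For smooth $X$, the crystalline comparison then follows from Theorem \ref{thm:etesse}. The last assertion follows from Theorem \ref{thm:isogeny}, since $E_0$ is finite projective. To choose one exponent at the level of sheaves, take a finite affine cover, and let $\Spec R$ be one of its members. For $f\in R$, each term of the two complexes on $\Spec R_f$ is the $V$-adic completion of a localization, so we check that bounded exponents persist as follows.

Write $A_r=W_r\Omega^*_R$ and $A'_r=\W_r\Omega^*_R$, and use the notation of the proof of Theorem \ref{thm:isogeny}. The map $f\colon M\to N$ there commutes with $V$ and $d$ and is $W(P)$-linear, so the same is true of $v$. Composing $vg$ with $M\to W\Omega^*_R$ gives a $W(R)$-linear map $\xi\colon\W\Omega^*_R\to W\Omega^*_R$ commuting with $V$ and $d$, with $\xi\zeta=p^{2b}$ and $\zeta\xi=p^{2b}$. It therefore induces compatible $W_r(R)$-linear maps $A'_r\to A_r$, inverse to $\zeta_r$ up to $p^{2b}$. These are maps of quasicoherent sheaves. Tensoring with $\E_{W_r(X)}$ and passing to the limit gives the exponent $2b$ on all of $\Spec R$.
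\end{proof}

\begin{corollary}
Let $\E$ be any crystal on a variety $X$, and $X_\bullet\to X$ a proper hypercover by smooth varieties. Then
$$R\Gamma(X,\W\Omega^*_{X,\E})[1/p]\simeq R\Gamma_{\mathrm{cris}}(X_\bullet/W,\E)[1/p].$$
\end{corollary}

\begin{proof}
By Theorem \ref{thm:initial}, Corollary \ref{cor:descent} applies to $R\mapsto\W\Omega^*_{R,\E}[1/p]$. Now use Theorem \ref{thm:B} on $X_\bullet$.
\end{proof}

\subsection{Comparison to convergent cohomology}\label{sec:convergent}

\begin{construction}\label{con:iso}
Let $\cF$ be a convergent isocrystal on a variety $X$, and let $Y=\Spec R$ be an affine variety over $X$. A finite set $S\subset R$ of algebra generators gives a presentation $R=A_S/I_S$, where $A_S=W\langle t_s:s\in S\rangle$. Let $]Y[_S$, $B_S$ and $B^\circ_S$ be as in \ref{para:conv}.

Define $\theta\colon A_S\to W(R_{\red})$ by $t_s\mapsto[s]$. It maps $I_S$ into the PD-ideal $VW(R_{\red})$, so $\theta(f)^p$ is divisible by $p$ for $f\in I_S$. The ring $W(R_{\red})$ is $p$-torsionfree and $p$-adically complete. So $\theta$ extends uniquely to a continuous map on $B^\circ_S$. It then gives a map of dg-algebras $\Omega^*_{B_S}\to\W\Omega^*_R[1/p]$, where the differentials of $B_S$ are the continuous ones. Put
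$$\W\Omega^*_{R,\cF}=\W\Omega^*_R[1/p]\otimes_{\Omega^*_{B_S}}\big(\Omega^*_{B_S}\otimes_{B_S}\cF(B_S)\big).$$

Suppose $u\colon R\to R'$ is a map over $X$ and $u(S)\subset S'$. Then $t_s\mapsto t_{u(s)}$ induces maps of tubes which commute with $\theta$, and $\cF(B_{S'})=B_{S'}\otimes_{B_S}\cF(B_S)$. Therefore $\W\Omega^*_{R,\cF}$ is independent of $S$, is functorial in $R$, and satisfies
$$\W\Omega^i_{R',\cF}=\W\Omega^i_{R'}[1/p]\otimes_{B_S}\cF(B_S).$$
As $\cF(B_S)$ is finite projective, Corollary \ref{cor:descent} applies. In particular, we obtain a complex of sheaves $\W\Omega^*_{X,\cF}$.

Restriction to the closed tube gives a map
$$c_Y\colon\varinjlim_S\Gamma(]Y[_S,\Omega^*\otimes\cF)\to\W\Omega^*_{R,\cF}$$
of presheaves of complexes. By \ref{para:conv}(a), the filtered colimit on the left represents $R\Gamma_{\conv}(Y/K,\cF)$. Zariski descent extends $c$ to all varieties over $X$.
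\end{construction}

\begin{proof}[Proof of Theorem \ref{thm:C}]
For (1), we show that $c_X$ is an isomorphism. Its source and target satisfy descent for proper hypercovers, by \ref{para:conv}(b) and Corollary \ref{cor:descent}. By de Jong's theorem and Zariski descent, it suffices to treat $c_Y$ for $Y=\Spec R$ smooth.

Fix $S$, and take $D$ and $\cL$ as in \ref{para:conv}(c). The map $\theta$ factors as $B^\circ_S\to D\to W(R)$, so $c_Y$ is represented by the composite of the first two arrows in
\begin{align*}
\Gamma(]Y[_S,\Omega^*\otimes\cF)&\to\widehat\Omega^*_{A_S}\otimes\cL(D)[1/p]\to W\Omega^*_R\otimes_D\cL(D)[1/p]\\
&\to\Big(\varprojlim_rW_r\Omega^*_R\otimes_D\cL(D)\Big)[1/p].
\end{align*}
The first arrow is a quasi-isomorphism by \ref{para:conv}(c), and the composite of the last two is one by \ref{para:conv}(d). It remains to show that the third arrow is bijective.

The value of $\cL$ on a smooth formal lift of $Y$ is a finite module which becomes projective after inverting $p$. So multiplication by some $p^c$ on it factors through a finite free module. The ring of that lift maps to $D$ by smoothness, so completed base change gives the same property for $\cL(D)$. The map $W\Omega^*_R\otimes_DN\to\varprojlim_r W_r\Omega^*_R\otimes_DN$ is natural in the $D$-module $N$ and bijective when $N$ is finite free. For $N=\cL(D)$, its kernel and cokernel are therefore killed by $p^c$. This proves (1).

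For (2), both complexes are unchanged when $R$ is replaced by $R_{\red}$, so assume $R$ reduced. The map $\theta\colon B^\circ_S\to W(R)$ is a PD-morphism for the ideals $(p)$ and $VW(R)$. With $h$ as in \ref{para:conv}(e), the composite $R\xrightarrow{h}B^\circ_S/p\to R$ is the absolute Frobenius. The crystal property, followed by $\phi$, gives horizontal isomorphisms
$$W(R)[1/p]\otimes_{B_S}\E^{\an}(B_S)\simeq E_1[1/p]\simeq E_0[1/p].$$
They are natural in $(R,S)$ and in the $F$-crystal. By Theorem \ref{thm:initial}, they identify $\W\Omega^*_{X,\E^{\an}}$ with $\W\Omega^*_{X,\E}[1/p]$. All the constructions are also functorial for the absolute Frobenius of $X$, using the semilinear maps $t_s\mapsto t_{s^p}$. Together with naturality for the morphism of $F$-crystals $\phi\colon F_X^*\E\to\E$, this gives compatibility with Frobenius.
\end{proof}

\subsection{Finiteness and comparison to rigid cohomology}\label{sec:finiteness}

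\begin{proof}[Proof of Theorem \ref{thm:D}]
Let $\Spec R\subset X$ be open, and choose $P\to R$ as in Theorem \ref{thm:isogeny}. Put $A^*=\W\Omega^*_R$. The cokernel of $W\Omega^*_P\to A^*$ is killed by a power of $p$, and $\W_1\Omega^*_P=\Omega^*_P$ is finite over $P$. Proposition \ref{prop:criterion} shows that $\W_1A^*$ is a finite $R$-module. As $A^*$ is $p$-torsionfree, we also see that $A^i=0$ for $i>\dim P$.

Let $W(R)$ act on the complex $A^*/p^r$ through $F^r$. By \ref{para:blm}(a), its cohomology is the $W(R)$-module $\W_rA^*$. The $p$-adic filtration has graded pieces $A^*/p$, whose cohomology is $\W_1A^*$ with $R$ acting through the $(r-1)$st power of Frobenius. This is a Noetherian module, so $\W_rA^*$ is Noetherian too. Tensoring with $E_0$ proves that $\W_r\Omega^i_{X,\E}$ is coherent.

By Corollary \ref{cor:sheaf}, $C=R\Gamma(X,\W\Omega^*_{X,\E})$ is computed by the alternating \v Cech complex of a finite affine cover. This is a bounded complex of $p$-torsionfree, $p$-adically complete $W$-modules. On each affine, $\W\Omega^*_{R,\E}$ is a term of a strict chain, so Proposition \ref{prop:strictification}(1) gives
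$$C\otimes^L_WW_r\simeq R\Gamma(X,\W_r\Omega^*_{X,\E}).$$
If $X$ is proper, coherence shows that the right side for $r=1$ has finite-dimensional total cohomology. A derived $p$-complete complex of $W$-modules with perfect reduction modulo $p$ is perfect, so $C$ is perfect. The comparison with rigid cohomology follows from Theorem \ref{thm:C} and \ref{para:conv}(a).
\end{proof}

\end{document}
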